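\documentclass[12pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\T{\mathcal{T}}
\def\C{\mathcal{C}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\title{The Daykin--H\"aggkvist conjecture for large latin squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{partial latin square} of order $n$ is a partly filled $n\times n$ array on $n$ symbols with no symbol repeated in a row or column. It is \emph{completable} if its empty cells can be filled without creating a repeat. In 1983 Daykin and H\"aggkvist conjectured that this is always possible when each row, column and symbol is used at most $n/4$ times. We prove this conjecture, with the exact bound $n/4$, for all sufficiently large $n$. We also show that a stronger conjecture, the partite version of Nash-Williams' conjecture on triangle decompositions, fails for every $n\equiv 4\pmod 8$.
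\end{abstract}

\section{Introduction}

Let $X$, $Y$ and $Z$ be disjoint $n$-sets of \emph{rows}, \emph{columns} and \emph{symbols}. A \emph{partial latin square} of order $n$ is a set $P\subseteq X\times Y\times Z$ of \emph{entries}, no two of which agree in two coordinates. It is a \emph{latin square} if $|P|=n^2$, and it is \emph{completable} if it is contained in a latin square of order $n$. Daykin and H\"aggkvist \cite{DH} conjectured that $P$ is completable whenever each row, column and symbol is in at most $n/4$ entries. Our main result confirms this for large $n$.

\begin{theorem}\label{T:main}
There is an integer $n_0$ such that, for all $n\geq n_0$, every partial latin square of order $n$ in which each row, column and symbol is in at most $n/4$ entries is completable. For each such $n$, the statement becomes false if $n/4$ is replaced by $\lfloor n/4\rfloor+1$.
\end{theorem}

The examples for the second assertion go back to Wanless \cite{Wan} (see Lemma~\ref{L:examples}(a)).

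The conjecture is a local counterpart of Evans' conjecture, proved in \cite{AH,Sme}, that any $n-1$ entries can be completed. De Vas Gunasekara and Horsley \cite{DVH} obtained the analogue of Evans' conjecture for large block designs. For the local problem, work of Chetwynd and H\"aggkvist, Gustavsson and Bartlett \cite{Bar} gave completions with about $10^{-4}$ in place of $1/4$. Barber, K\"uhn, Lo, Osthus and Taylor \cite{BKLOT} reduced the problem to its fractional relaxation, at the cost of an error $o(n)$. Fractional results then raised the constant to $1/25$ (Bowditch and Dukes \cite{BD}), $2/25$ (Yu and Feng \cite{YF}), $1/5$ (He and Cheng \cite{HC}) and $0.231$ (Allsop, Bowtell, Lesgourgues and Petrova \cite{ABLP}).

The entries of $P$ are edge-disjoint triangles in the complete tripartite graph $K$ with parts $X,Y,Z$, and completing $P$ amounts to decomposing the remaining edges into triangles. A subgraph of $K$ is \emph{divisible} if each vertex $v$ has the same number $d(v)$ of neighbours in each of the two parts not containing it. It has been conjectured that, for large $n$, every divisible spanning subgraph with all $d(v)\geq 3n/4$ has a triangle decomposition (see \cite{BKLOT} and \cite[Conjecture~1.1]{ABLP}). This is the partite version of Nash-Williams' conjecture, whose original form was recently proved by Delcourt and Postle \cite{DP}. It would imply the first part of Theorem~\ref{T:main}, but it is false.

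\begin{theorem}\label{T:counter}
For each $n\equiv4\pmod 8$ there is a divisible spanning subgraph of $K$ that has $d(v)=3n/4$ for every vertex $v$ and has no triangle decomposition.
\end{theorem}

So a proof of Theorem~\ref{T:main} must use the fact that the missing edges themselves form triangles. No such assumption is needed for the fractional problem. For a set $\T$ of triangles of a graph, a \emph{fractional $\T$-decomposition} is an assignment of nonnegative weights to $\T$ that gives each edge total weight $1$.

\begin{theorem}\label{T:frac}
Let $H$ be a divisible tripartite graph and let $\T$ be a set of triangles of $H$. If each edge $uv$ is in at least $\frac23\max\{d(u),d(v)\}$ triangles of $\T$, then $H$ has a fractional $\T$-decomposition.
\end{theorem}

The hypothesis holds for the set of all triangles when every $d(v)\geq3n/4$. Applied to the tensor product of a graph with $K_3$, the theorem gives a short proof of the fractional Nash-Williams theorem of \cite{DP}. It also gives a fractional answer, for triangles, to the question in \cite{DVH} of which conditions on the number of triangles per edge force a decomposition. Other sufficient conditions with a prescribed set $\T$ appear in \cite{DLP}.

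Theorem~\ref{T:frac} and \cite{BKLOT} would give Theorem~\ref{T:main} only with $n/4-o(n)$ in place of $n/4$, and most of our work goes into removing this error. The overall plan, combining fractional stability, absorption and an analysis of the extremal cases, is that of \cite{DP}, although the individual steps are carried out differently.

\section{Preliminaries}

Let $V=X\cup Y\cup Z$. We direct the edges of $K$ from $X$ to $Y$, from $Y$ to $Z$ and from $Z$ to $X$, and write $uv$ for an edge directed from $u$ to $v$. A \emph{chain} is an integer combination of edges, and its \emph{size} is the sum of the absolute values of its coefficients. A subgraph is identified with the sum of its edges. So is a walk, with a minus sign for each edge traversed backwards. For a chain $c$, the vector $\partial c\in\mathbb Z^V$ records the net inflow at each vertex, and $c$ is a \emph{circulation} if $\partial c=0$. Thus a subgraph is divisible exactly when it is a circulation. Functions on edges are extended linearly to chains.

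Given a partition of $V$ into two \emph{sides}, an edge or triangle is \emph{inner} if it lies within a side. Let $\varphi(e)=2$ for inner edges and $\varphi(e)=-1$ for the others. Then $\varphi$ is $6$ on inner triangles and $0$ on all other triangles. If one side meets the parts in $n/2+a$, $n/2+b$ and $n/2+c$ vertices, then the number of inner entries in any latin square is therefore
\begin{equation}\label{E:count}
\tfrac16\varphi(K)=\tfrac14n^2+ab+bc+ca.
\end{equation}
We first establish the second part of Theorem~\ref{T:main} and Theorem~\ref{T:counter}.

\begin{lemma}\label{L:examples}
\begin{itemize}
\item[\textup{(a)}] For each $n\geq14$ there is an uncompletable partial latin square of order $n$ in which each row, column and symbol is in $\lfloor n/4\rfloor+1$ entries.
\item[\textup{(b)}] If $n=4m$ with $m$ odd, there is a divisible spanning subgraph of $K$ with all $d(v)=3m$ and no triangle decomposition.
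\end{itemize}
\end{lemma}

\begin{proof}
For (a), take sides meeting each part in $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$ vertices. On each side take $\lfloor n/4\rfloor+1$ disjoint transversals of a latin square with an orthogonal mate, which exists by \cite{BSP}. This gives at least $(n^2+n)/4$ inner entries, whereas \eqref{E:count} is at most $(n^2+3)/4$.

For (b), give each vertex $v$ a side in $\{0,1\}$ and a label $b_v\in\{0,1\}$, with each combination occurring $m$ times in each part. Keep all edges between the sides, the edges within side $0$ whose ends have different labels, and the edges within side $1$ whose ends have equal labels. Then all $d(v)=3m$ and $\varphi$ sums to zero, so a decomposition can contain no inner triangle. Define
\[
c(uv)=\begin{cases}
0&\text{within side $0$,}\\
b_u&\text{within side $1$,}\\
b_ub_v+b_v&\text{from side $0$ to side $1$,}\\
b_ub_v&\text{from side $1$ to side $0$.}
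\end{cases}
\]
Consider a triangle with an inner edge $uv$ and third vertex $w$ on the other side. Its $c$-value is $2b_w$ if $uv$ is in side $0$, and $2b_u+2b_ub_w$ otherwise. These values are even, but $c$ sums to the odd number $15m^2$ over the graph.
\end{proof}

We will use three known results. The first is a special case of a theorem of Ehard, Glock and Joos.

\begin{theorem}[\cite{EGJ}]\label{T:nibble}
Let $\epsilon=1/900$ and let $\Delta$ be sufficiently large. Consider a $3$-uniform hypergraph with maximum degree at most $\Delta$, maximum codegree at most $\Delta^{1/2}$ and at most $\exp(\Delta^{\epsilon^2})$ edges. Given at most $\exp(\Delta^{\epsilon^2})$ sets of edges, each of size at least $\Delta^{3/2}$, there is a matching with $(1\pm\Delta^{-\epsilon})|E|/\Delta$ edges in each given set $E$.
\end{theorem}

The second is the existence of linear superconcentrators, due to Valiant. The degree bound is obtained by replacing large fans of arcs by binary trees.

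\begin{theorem}[see \cite{Pip}]\label{T:super}
For each $N$ there is a digraph with $O(N)$ vertices and bounded maximum degree, having $N$ designated sources and $N$ designated sinks, in which any $k$ of these sources are joined to any $k$ of these sinks by $k$ vertex-disjoint paths, for every $k\leq N$.
\end{theorem}

The third is a standard consequence of the regularity and embedding lemmas.

\begin{theorem}[see \cite{KS}]\label{T:reg}
Let $h$ be fixed and let $H$ be a graph whose $O(n)$ vertices are coloured with $O(1)$ colours. By deleting $o(n)$ vertices, and $o(n)$ edges at each vertex, one can obtain a graph $H'$ with the following property. For each subgraph $J$ of $H'$ with at most $h$ vertices, $H$ contains a colour-preserving copy of the blow-up of $J$ in which each vertex is replaced by $h$ vertices.
\end{theorem}

\section{Proof of Theorem~\ref{T:frac}}

As in \cite{Gar,DP}, we pass to the dual problem and pay for edges of negative weight using the triangles that contain them. Modifying the dual weights by vertex potentials is an idea used in \cite{ABLP}. Here we choose the potentials by minimising a $4/3$-power norm, so that the following inequality applies. Let
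\[m(a,b,c)=\frac{3(a^2+b^2)}{4(a^3+b^3+c^3)}.\]

\begin{lemma}\label{L:ineq}
If $a,b,b',c\geq0$ and $a+c>0$, then $a\,m(a,b,c)+c\,m(c,b',a)\leq1$, with equality only if $a=b=b'=c$.
\end{lemma}

\begin{proof}
Call the two summands $s$ and $s'$, and let $f(x)=16x^3/(1+12x^2)$, which is strictly increasing. If $s>0$, the AM--GM inequality gives $3ab^2\leq4sb^3+a^3/(4s^2)$, and so
\[4s(a^3+c^3)=3a^3+3ab^2-4sb^3\leq a^3\bigl(3+\tfrac1{4s^2}\bigr).\]
Hence $f(s)\leq a^3/(a^3+c^3)$, which also holds if $s=0$. Similarly $f(s')\leq c^3/(a^3+c^3)$, so $f(s)+f(s')\leq1$. On the other hand,
\[f(s)+f(1-s)=1+\frac{3(1-2s)^4}{(1+12s^2)(1+12(1-s)^2)}\geq1.\]
Thus $s'\leq1-s$. Equality forces $s=s'=1/2$ and $a=c$, and then equality in AM--GM gives $b=a$ and $b'=c$.
\end{proof}

For $\theta>0$, call a triple of nonnegative numbers \emph{$\theta$-uneven} if its maximum is at least $1+\theta$ times its minimum. Normalise $a+c=1$ and let $b,b'$ range over $[0,\infty]$. By compactness there is an $\eta=\eta(\theta)>0$ such that the inequality in Lemma~\ref{L:ineq} remains true when $m$ is multiplied by $1+\eta$ on all $\theta$-uneven triples. Denote this modified function by $m_\theta$.

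\begin{lemma}\label{L:dual}
Let $H$ be a divisible tripartite graph with no fractional $\T$-decomposition. Then there are numbers $p_v\geq0$ for $v\in V(H)$, not all zero, and functions $g,\pi:E(H)\to[0,\infty)$ such that
\begin{itemize}
\item[\textup{(i)}] $g(T)\geq p_u^3+p_v^3+p_w^3$ for each $T=uvw\in\T$;
\item[\textup{(ii)}] $g(H)<\sum_vd(v)p_v^3$;
\item[\textup{(iii)}] $g(e)=0$ whenever $\pi(e)>0$, and at each vertex $v$ both the entering edges and the leaving edges have total $\pi$-weight $p_v$.
\end{itemize}
Let $t(e)$ be the number of triangles of $\T$ on $e$, and let $t_\theta(e)$ be the number of these whose $p$-values are $\theta$-uneven. Then, for every $\theta>0$,
\begin{equation}\label{E:key}
g(H)\geq\tfrac34\sum_{uv}\pi(uv)(p_u^2+p_v^2)\bigl(t(uv)+\eta(\theta)t_\theta(uv)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Farkas' lemma gives $\omega:E(H)\to\mathbb R$ with $\omega(H)<0$ and $\omega(T)\geq0$ for all $T\in\T$. Among all real vectors $\alpha,\beta$ such that
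\[g(uv):=\omega(uv)+\alpha_u+\beta_v\geq0\quad\text{for each edge $uv$,}\]
choose a pair minimising $\frac34\sum_v|\alpha_v+\beta_v|^{4/3}$. The minimum is attained because the feasible vectors $\alpha+\beta$ form a nonempty polyhedron. Increasing $\alpha_v$ preserves feasibility, so $\alpha_v+\beta_v=p_v^3$ for some $p_v\geq0$. Now (i) is immediate, (ii) follows from divisibility, and (ii) shows that $p\neq0$. The objective is differentiable and the constraints are linear, so there are Lagrange multipliers $\pi(e)\geq0$. The optimality conditions are exactly (iii).

For each edge $uv$ with $\pi(uv)>0$ and each $uvw\in\T$, place a load $\pi(uv)m_\theta(p_u,p_v,p_w)$ on each of $vw$ and $wu$. By (iii), a loaded edge $wu$ receives in total at most $p_um_\theta(p_u,b,p_w)+p_wm_\theta(p_w,b',p_u)$ for some $b,b'$, and this is at most $1$. So $g(H)$ is at least the load-weighted sum of $g$. Since $g(uv)=0$, we have $g(vw)+g(wu)\geq p_u^3+p_v^3+p_w^3$, and \eqref{E:key} follows.
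\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:frac}]
If there is no fractional $\T$-decomposition, then \eqref{E:key} and (iii) give
\[g(H)\geq\tfrac12\sum_{uv}\pi(uv)\bigl(d(u)p_u^2+d(v)p_v^2\bigr)=\sum_vd(v)p_v^3,\]
which contradicts (ii).
\end{proof}

\section{Proof of Theorem~\ref{T:main}}

Suppose that there is a counterexample $P$ for each $n$ in an infinite sequence. Asymptotic notation refers to this sequence and is uniform over vertices and edges. All assertions are for large $n$, and we pass to subsequences freely. ``Almost'' allows an error of $o(n)$ vertices, or of $o(n^2)$ edges or entries. Let $F$ be the union of the triangles of $P$ and let $G=K-F$. Each vertex has at most $n/4$ $F$-neighbours in each part.

A \emph{split} is a partition of $V$ into two sides, each meeting each part in $n/2+o(n)$ vertices, such that $P$ has $n^2/4-o(n^2)$ inner entries. A \emph{quartering} is a partition of $V$ into four \emph{classes}, each meeting each part in $n/4+o(n)$ vertices, such that $n^2/4-o(n^2)$ entries lie within classes. We may assume that we are in one of the following situations, in which we fix $r$ splits.
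\begin{itemize}
\item $r=3$: there is a quartering. We fix the three splits obtained by pairing its classes.
\item $r=1$: there is a split, but no subsequence has a quartering. We fix this split and call its sides the classes.
\item $r=0$: no subsequence has a split.
\end{itemize}
Let $\varphi_i$ be the function associated with split $i$, and from now on let $\varphi=(\varphi_1,\ldots,\varphi_r)$. We write \emph{$i$-inner} for inner with respect to split $i$. A triangle $T$ is \emph{allowed} if $\varphi(T)=0$.

Let $D_i(v)$ be $n/4$ minus the number of $i$-inner entries containing $v$, and let $D_i$ be $n^2/4$ minus the total number of $i$-inner entries. Then $\sum_vD_i(v)=3D_i=o(n^2)$. Choose a positive $\zeta=o(1)$ with all $D_i\leq\zeta^3n^2$. Let $W_0$ be the set of vertices with $D_i(v)\geq\zeta n$ for some $i$, so that $|W_0|\leq9\zeta^2n$. Move each vertex of $W_0$ to a class containing as many as possible of its $F$-neighbours outside $W_0$. From now on all notation refers to the resulting splits. Let $W$ consist of those $v\in W_0$ that still have $D_i(v)\geq\zeta n$ for some $i$. Then $|W|=o(\zeta n)$, and $D_i(v)=o(n)$ for all $i$ and all $v\notin W$. If $r=0$, then $W=\emptyset$.

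Let $G_0$ be obtained from $G$ by deleting $W$ and, if $r=3$, all edges within classes. A \emph{trimmed graph} is a graph $H$ obtained from $G_0$ by deleting $o(n)$ vertices, and $o(n)$ edges at each vertex. A \emph{trimmed pair} $(H,\T)$ consists of a trimmed graph and a set $\T$ of its allowed triangles that omits only $o(n)$ allowed triangles on each edge.

For $r>0$, a \emph{cluster} is the intersection of a class with a part. Let $Q$ be the graph on the clusters that joins two clusters when they are in different parts and different classes. Each vertex of a trimmed graph is adjacent to almost all of each cluster joined to its own in $Q$. When $r=1$, we write $X^0,X^1,\ldots,Z^1$ for the clusters, $Q$ is a directed hexagon, and each vertex also has $n/4+o(n)$ \emph{inner neighbours} in each of the other two clusters on its side. It follows that
\begin{equation}\label{E:half}
\text{if $r>0$, each edge of a trimmed pair is in $n/2+o(n)$ triangles of $\T$.}
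\end{equation}

Let $\Lambda$ be the lattice of values of $\varphi$ on circulations in $Q$, with $\Lambda=\{0\}$ if $r=0$, and fix a basis of $\Lambda$. Every circulation in $G_0$ has its value in $\Lambda$. To see this, replace any edge within a class by the rest of an allowed triangle, and project to $Q$. Conversely, every trimmed graph contains a copy of $Q$ when $r>0$, and so has circulations of size $O(1)$ whose values are the basis vectors.

A statement about all trimmed graphs holds uniformly over those with a given $o(n)$ bound, since we may select a worst one for each $n$. This gives the following \emph{greedy principle}. Suppose that $\delta=o(1)$ and that we have $O(\delta n^2)$ tasks. Each has $O(1)$ prescribed vertices, called its roots, and each vertex is a root of $O(\delta n)$ tasks. Suppose that each task can be performed with $O(1)$ edges in any trimmed graph containing its roots. Then, in a trimmed graph containing all the roots, we can perform the tasks edge-disjointly so that each vertex is involved in $O(\sqrt\delta\,n)$ of them. Indeed, before each task we discard the used edges and all vertices, other than its roots, that have been used $\sqrt\delta\,n$ times.

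We will reduce $G$ to a trimmed graph $H$ with $\varphi(H)=0$ (Lemma~\ref{L:clean}). We then show that $\varphi$ is the only arithmetic obstruction (Lemma~\ref{L:fill}), find fractional decompositions (Lemma~\ref{L:robust}) and construct an absorber (Lemma~\ref{L:omni}). The first lemma is the point at which the graphs of Theorem~\ref{T:counter} are excluded.

\begin{lemma}\label{L:close}
Let $r=1$. After passing to a subsequence, there are a constant $\gamma>0$ and a cluster $U$ for which the following hold, where two vertices of $U\setminus W$ are \emph{close} if they have at least $\gamma n$ common inner neighbours.
\begin{itemize}
\item[\textup{(a)}] Any two vertices of $U\setminus W$ are close, or there are $\gamma n$ vertices close to both.
\item[\textup{(b)}] Every trimmed graph contains an inner triangle.
\end{itemize}
\end{lemma}

\begin{proof}
If (a) cannot be arranged, then it fails in every cluster for some $\gamma=o(1)$. Two vertices that are not close then have almost complementary inner neighbourhoods. So almost all vertices of each cluster fall into two halves, with the vertices of a half having almost equal inner neighbourhoods and the two halves having almost complementary ones. By the degrees, each half has size $n/4+o(n)$. Thus $F$ is almost the blow-up of a $2$-regular graph on the twelve halves. Each half meets $\Omega(n^2)$ entries, and entries are edge-disjoint triangles of $F$. So this $2$-regular graph consists of four triangles. They give a quartering, which is a contradiction.

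For (b), suppose that a trimmed graph has no inner triangle. Then the ends of each inner edge have almost complementary neighbourhoods in the third cluster on their side. Hence close vertices have almost equal neighbourhoods in one of the other two clusters on their side, and consequently in both. By (a), all remaining vertices of $U$ have almost equal inner neighbourhoods. This is impossible, because each vertex of those two clusters has $n/4+o(n)$ neighbours in $U$.
\end{proof}

Next we isolate the vertices of $W$ by finding matchings in their neighbourhoods, as in \cite{NSW,DVH}. The difficulty is that \eqref{E:count} prescribes the exact number of inner triangles for each split.

\begin{lemma}\label{L:clean}
One can remove edge-disjoint triangles from $G$ so that the vertices of $W$ become isolated and the rest is a divisible trimmed graph $H$ with $\varphi(H)=0$.
\end{lemma}

\begin{proof}
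We may assume that $r>0$. Let $N_i$ be one sixth of the value of $\varphi_i$ on the current graph. It is an integer, which drops by $1$ when an $i$-inner triangle is removed and is unchanged by removing any other triangle. By \eqref{E:count}, initially $N_i=D_i+ab+bc+ca=o(n^2)$, where $a,b,c=o(n)$ describe split $i$. Let $\kappa=\max\{a,b,c\}-\min\{a,b,c\}$. Counting the inner entries on each side through its smallest part gives $D_i\geq\kappa n/4$. As $ab+bc+ca\geq-3\kappa^2$, we have
\begin{equation}\label{E:budget}
N_i\geq(1-o(1))D_i.
\end{equation}

We first cover each edge $uv$ within $W$ by a triangle whose third vertex is outside $W$. We require that it is not $i$-inner if $D_i(u),D_i(v)<\zeta n$. At most two splits satisfy this condition, and each of them having $u,v$ on the same side requires the third vertex to be on the other side. If there is such a requirement, then at least $n/4-o(n)$ vertices meet all the requirements, and almost all of them are adjacent to $u$ and $v$. Otherwise any common neighbour will do. So the triangles can be chosen greedily. At most $|W|\cdot3D_i/(\zeta n)=o(D_i)$ of them are $i$-inner, so \eqref{E:budget} still holds.

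Now we treat each $v\in W$ in turn, finding a perfect matching in its neighbourhood and removing the corresponding triangles. This removes only $o(n)$ edges at each vertex outside $W$. In describing the matching we suppose that $v\in X$. We write $y_j$ and $z_j$ for the numbers of neighbours of $v$ in class $j$ that lie in $Y$ and $Z$, and $d=\sum y_j=\sum z_j\geq3n/4-o(n)$.

\textbf{Case 1:} Suppose that $r=1$. Choose a side $s$ with $k:=y_s+z_s-d\geq0$. The graph between $Y^s\setminus W$ and $Z^s\setminus W$ is almost regular, so it has a matching of size $n/2-o(n)$. At least $y_s+z_s-n/2-o(n)>k$ of these edges lie in the neighbourhood of $v$. Take $k$ of them. The other neighbours can be matched across the split, since they form two balanced, almost complete bipartite graphs with parts of size at least $n/4-o(n)$.

This uses inner triangles only if $k>0$ and $v$ is on side $s$. In that event the choice of the side of $v$ gives $k=o(n)$. Also $v$ has at most $n/4+o(n)$ $F$-neighbours on its own side, so $D_1(v)\geq n/9$. Hence only $o(D_1)$ inner triangles are used in total, and $N_1\geq0$ at the end. By Lemma~\ref{L:close}(b) and the greedy principle, we can remove exactly $N_1$ further inner triangles and leave a trimmed graph.

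\textbf{Case 2:} Suppose that $r=3$. The sum of the three functions $\varphi_i$ is $6$ on edges within classes and $0$ elsewhere. So $\sum_iN_i$ is always the number of remaining edges within classes.

We begin by reserving some inner triangles for each $v\in W$. When discussing $v$, number the classes so that $v$ is in class $1$, index each split by the class $j\in\{2,3,4\}$ that it pairs with class $1$, and let $\{j,j',j''\}=\{2,3,4\}$. Let $e$ be the number of entries containing $v$. Let $h_a$ be the number of $F$-neighbours of $v$ in class $a$ that are outside $W$. Put
\[c_j=\tfrac12(h_{j'}+h_{j''}),\qquad t_j=\tfrac12(h_1+h_j),\qquad b_j=\bigl\lfloor\tfrac9{10}c_j+\tfrac14(\tfrac n4-e)\bigr\rfloor.\]
Then $c_j+t_j=e-o(n)$. By the choice of the class of $v$, we have $h_1\geq h_j-o(n)$ and $t_j\geq e/4-o(n)$.

For a fixed split $i$, the corresponding numbers $c_j$ sum over $W$ to at most the number of entries that are not $i$-inner, since each such entry has two edges across the split. The numbers $n/4-e$ sum to at most $3(n^2/4-|P|)$. So the reserves $b_j$ for split $i$ sum to at most $\frac9{10}D_i\leq N_i$. Also
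\[y_1+z_1=\tfrac n2-h_1+o(n)=c_2+c_3+c_4+2(\tfrac n4-e)+o(n).\]
Lowering the $b_j$ by $o(n)$ if necessary, while keeping them nonnegative, we may therefore assume that $b_2+b_3+b_4\leq y_1+z_1$ for each $v$.

We maintain the property that each $N_i$ is at least the total reserve for split $i$ of the untreated vertices. No edges remain within $W$, so $\sum_iN_i$ is at least the sum of $y_1+z_1$ over these vertices. Hence, when we reach $v$, there are integers $k_j\geq b_j$ with $k_2+k_3+k_4=y_1+z_1$ such that using $k_j$ inner triangles for each split $j$ preserves the property. We will find a matching with exactly $k_j$ edges between classes $1$ and $j$, and no edge within a class. We claim that
\begin{equation}\label{E:hall}
s_j:=k_j+d-y_1-z_1-y_j-z_j\geq0,\qquad k_{j'}+k_{j''}\geq\max\{z_1-y_j,\;y_1-z_j\}.
\end{equation}
Up to errors $o(n)$, we have
\[s_j=k_j+t_j-c_j,\qquad \max\{z_1-y_j,\;y_1-z_j\}\leq e-h_1,\qquad c_{j'}+c_{j''}=e-h_1+t_j\leq e.\]
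So both inequalities in \eqref{E:hall} hold with a margin of at least $t_j-\frac{e}{10}+\frac14(\frac n4-e)-o(n)>\frac n{30}$.

Any two of the $y_a$ sum to at least $n/4-o(n)$, and the same holds for the $z_a$. If $y_j<n/100$ for some $j\neq1$, match those vertices greedily into the larger of the sets counted by $z_{j'}$ and $z_{j''}$. Do the same with $Y$ and $Z$ interchanged. This uses fewer than $n/50$ edges and avoids class $1$. Update $y_a,z_a,d$ to count unmatched neighbours. Then \eqref{E:hall} still holds, and each $y_j$ or $z_j$ with $j\neq1$ is either $0$ or at least $n/100$.

Form a multigraph on $\{1,2,3,4\}$ with $k_j$ edges between $1$ and $j$, and $s_j$ edges between $j'$ and $j''$. It has $d$ edges, and each vertex $a$ has degree $y_a+z_a$. Each set $A$ of its vertices spans at most $\sum_{a\in A}y_a$ edges. For $|A|=2$ this is the second inequality in \eqref{E:hall}, and otherwise it follows from the degrees. By Hall's theorem the multigraph has an orientation with outdegrees $y_a$ and indegrees $z_a$. If it has $x_{ab}$ arcs from $a$ to $b$, we match $x_{ab}$ neighbours of $v$ in class $a$ of $Y$ to neighbours in class $b$ of $Z$.

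To do so, let $\xi=o(n)$ bound the number of non-neighbours that a vertex outside $W$ has in a cluster joined to its own in $Q$. First treat the pairs with $0<x_{ab}\leq2\xi$ greedily, which is possible because one of the two sets involved has size at least $n/100$. Then allocate the remaining vertices to the other pairs arbitrarily. Each resulting bipartite graph is balanced and has minimum degree at least half its part size, so it has a perfect matching.

When $W$ has been treated, all $N_i\geq0$. The $\sum_iN_i$ remaining edges within classes form a graph of maximum degree $o(n)$. Assign $N_i$ of them to split $i$. Using the greedy principle, cover each by a triangle whose third vertex is in the class paired with its own by the assigned split. Now every $N_i$ is zero.
\end{proof}

\begin{lemma}\label{L:fill}
For each $k$ there is a $k'$ such that the following holds for every trimmed pair $(H,\T)$. Each circulation $c$ in $H$ of size at most $k$ with $\varphi(c)=0$ is a sum of at most $k'$ terms $\pm T$ with $T\in\T$.
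\end{lemma}

\begin{proof}
Call two chains \emph{equivalent} if they differ by a number of terms $\pm T$ that is bounded in terms of $k$. We will use only boundedly many equivalences. Regard $c$ as a sum of closed walks. The \emph{link} of $v$ is the graph on the neighbours of $v$ whose edges form triangles of $\T$ with $v$. A path $u,v,u'$ is equivalent to any path of bounded length from $u$ to $u'$ in the link of $v$.

When $r>0$, each new vertex below is chosen from $\Omega(n)$ candidates. By excluding $o(n)$ of these, we ensure that it is adjacent to every earlier vertex in a cluster joined to its own in $Q$, and that every allowed triangle it forms with earlier vertices is in $\T$.

\textbf{Case 1:} Suppose that $r=3$. Choose a copy of $Q$ on new vertices, and let $v^*$ be its vertex in the cluster of $v$. The links of $v$ and $v^*$ share a hexagon in this copy, to which the neighbours of $v$ on $c$ are attached. So we may replace each vertex $v$ of $c$ by $v^*$, one at a time, and assume that $c$ lies in $Q$.

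The graph $Q$ has $12$ vertices, $36$ edges and $24$ triangles, and all its links are hexagons. Give a triangle the sign of the permutation listing its classes in $X,Y,Z$ followed by the unused class. The two triangles on any edge have opposite signs. So the triangles form a connected orientable surface of Euler characteristic $0$, which is a torus. Its group of circulations modulo triangles is $\mathbb Z^2$. The directed hexagons using only two classes have $\varphi$-values $(12,-6,-6)$ and its permutations, which have rank $2$. Hence $\varphi$ is injective on this group, and $c$ is equivalent to $0$.

\textbf{Case 2:} Suppose that $r=1$. Call an edge \emph{crossing} if it is not inner. Each inner edge is equivalent to a path of two crossing edges, so assume that $c$ has only crossing edges. We show that every $4$-cycle of crossing edges is equivalent to $0$. We can then move $c$ into a copy of the hexagon $Q$ as in Case~1, where $\varphi(c)=0$ forces $c=0$.

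A crossing path $v,u,v'$ with $v,v'$ in the same cluster is equivalent to $v,u',v'$, where $u'$ is a new inner neighbour of $u$. This has two consequences. First, any crossing $4$-cycle is equivalent to one lying between two clusters. Second, such a cycle can be transferred to the next pair of clusters around $Q$. So we need only consider a cycle $x,z,x',z'$ with $x,x'$ in the cluster $U$ of Lemma~\ref{L:close}, say $U=X^0$, and $z,z'\in Z^1$. By Lemma~\ref{L:close}(a), splitting it into two cycles if necessary, we may assume that $x$ and $x'$ are close.

If they have $\Omega(n)$ common neighbours in $Y^0$, choose a new one $y$. Then $z,x,z'$ and $z,x',z'$ are both equivalent to $z,y,z'$, as required. Otherwise they have $\Omega(n)$ common neighbours in $Z^0$, and we argue in the same way after transferring the cycle to $X^0$ and $Y^1$.

\textbf{Case 3:} Suppose that $r=0$. Call a vertex a \emph{hub} if its link has connected intersection with the link of every other vertex in its part. These intersections have minimum degree at least $n/4-o(n)$, so they have bounded diameter when connected.

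Suppose that there is a hub, say $z_0\in Z$, with neighbourhood $N_0$. Replace each edge of $c$ between $X$ and $Y$ by a path through $Z$. Any passage $z,x,z'$ through $X\setminus N_0$ can be replaced by a path $z,y,z'',y',z'$ in the link of $x$ with $y,y'\in N_0$. This is because each of $y,y',z''$, chosen in that order, need only be adjacent to three earlier vertices. Treat $Y\setminus N_0$ similarly. Now $c$ alternates between $Z$ and $N_0$. Each passage $u,z,u'$ through $Z$ is equivalent to $u,z_0,u'$, so $c$ is equivalent to a circulation in a star, which is $0$.

It is enough to have a hub after deleting $o(n)$ vertices. Indeed, we can replace each edge of $c$ between deleted vertices by a path of length $2$, and then reroute $c$ through the links of the deleted vertices. Suppose for a contradiction that no such deletion gives a hub.

Consider $z,z'\in Z$ whose links have disconnected intersection. This intersection has parts of size at least $n/2-o(n)$, and each of its vertices misses at most $n/4+o(n)$ vertices of the other part. So it consists of two components $A_1\cup B_1$ and $A_2\cup B_2$, where the sets $A_i\subseteq X$ and $B_i\subseteq Y$ have size $n/4+o(n)$. Each vertex of the pairs $(A_1,B_2)$ and $(A_2,B_1)$ is $F$-adjacent to almost all of the other set in its pair. Call such a pair a \emph{block}. Moreover, the $F$-neighbourhoods of $z$ and $z'$ in $X$ have size $n/4-o(n)$ and almost partition $X\setminus(A_1\cup A_2)$.

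By the degree bound on $F$, two blocks between the same parts are almost equal or almost disjoint. As there is no hub, each vertex of $H$ is in $n/4-o(n)$ entries and has no $F$-neighbour in some two blocks between the other parts. But each block contains $F$-neighbours of some vertex of $H$ in the third part. So there are at least three blocks between any two parts, and almost all the remaining vertices form a fourth. Delete the $o(n)$ vertices whose $F$-neighbourhoods do not almost agree with these blocks, and choose $z,z'$ as above in what remains. Then $A_1\cup A_2$ is almost the set of $X$-vertices of two blocks between $X$ and $Y$, and also of two blocks between $X$ and $Z$. These four blocks form one side of a split, contrary to $r=0$.
\end{proof}

A trimmed pair may narrowly fail the hypothesis of Theorem~\ref{T:frac}. We next show that the conclusion survives.

\begin{lemma}\label{L:robust}
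If $(H,\T)$ is a trimmed pair such that $H$ is divisible and $\varphi(H)=0$, then $H$ has a fractional $\T$-decomposition.
\end{lemma}

\begin{proof}
\textbf{Case 1:} Suppose that $r>0$. Let $\omega:E(H)\to\mathbb R$ be nonnegative on each triangle of $\T$. By Farkas' lemma it suffices to prove that $\omega(H)\geq0$. Let $\xi n$ bound the error in \eqref{E:half}, where $0<\xi=o(1)$, and let $M=\xi^{-1/4}$. With sums over $\T$, put
\[\mu(e)=n^{-1}\sum_{T\ni e}\omega(T),\qquad\mu(v)=n^{-2}\sum_{T\ni v}\omega(T),\qquad\mu=n^{-3}\sum_T\omega(T).\]
Call a triangle $T$ \emph{light} if $\omega(T)\leq M\mu(e)$ for one of its edges $e$. Call an edge $e$ light if $\mu(e)\leq M\mu(v)$ for one of its ends $v$, and call a vertex $v$ light if $\mu(v)\leq M\mu$. By Markov's inequality, only $O(n/M)$ triangles on each edge, edges at each vertex, or vertices in total fail to be light.

Fix a light vertex $v_0$. For each other $v$ choose a path $P_v$ of length $2$ from $v_0$ to $v$ with light edges and light middle vertex, and let $P_{v_0}=0$. Also choose circulations of size $O(1)$, on light vertices and edges, whose $\varphi$-values are the basis of $\Lambda$. Subtract from $\omega$ a linear function of $\varphi$ and then a potential difference, so that it vanishes on these circulations and on every $P_v$. This changes neither $\omega(H)$ nor any $\omega(T)$ with $T\in\T$.

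For an edge $e=uv$, add a bounded combination of the chosen circulations to $P_u+e-P_v$ so that its $\varphi$-value is $0$. Its $\omega$-value is still $\omega(e)$. Apply Lemma~\ref{L:fill} using only $u$, $v$, $e$ and light vertices, edges and triangles. This gives
\[|\omega(e)|=O\bigl(M^3(\mu(e)+\mu(u)+\mu(v)+\mu)\bigr),\]
and hence $\sum_e|\omega(e)|=O(M^3n^2\mu)$. By \eqref{E:half},
\[\tfrac n2\,\omega(H)\geq n^3\mu-\xi n\sum_e|\omega(e)|\geq\bigl(1-O(\xi^{1/4})\bigr)n^3\mu\geq0.\]

\textbf{Case 2:} Suppose that $r=0$ and that there is no fractional $\T$-decomposition. Take $p,g,\pi$ from Lemma~\ref{L:dual} and let $\Psi=\sum_vp_v^3$. We will first show that $p$ is almost constant, and then construct a split.

Here $t(uv)\geq d(u)+d(v)-n-o(n)\geq(\frac23-o(1))\max\{d(u),d(v)\}$. Comparing \eqref{E:key} with Lemma~\ref{L:dual}(ii) gives
\[\sum_{uv}\pi(uv)(p_u^2+p_v^2)\,t_\theta(uv)=o(n\Psi)\]
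for each fixed $\theta$, and hence for some $\theta=o(1)$. So there is a set of \emph{good} edges, each with $\pi(e)>0$ and $t_\theta(e)=o(n)$, that contributes all but $o(\Psi)$ of the sum $\sum\pi(uv)(p_u^2+p_v^2)=2\Psi$. Replacing $(p,\pi,g)$ by $(\lambda p,\lambda\pi,\lambda^3g)$, assume that the largest value of $p$ at an end of a good edge is $1$. Then $\Psi\leq3n+o(n)$.

Let $S_j=\{v:e^{-j\theta}\leq p_v\leq e^{j\theta}\}$. Choose $j$ with $1\leq j\leq\theta^{-1/2}$ and $|S_{j+1}\setminus S_j|=o(n)$, and let $S=S_j$. Then $p_v=1+o(1)$ on $S$. All but $o(n)$ of the $\pi$-weight meeting $S$ lies on good edges within $S$, and each of those edges has all but $o(n)$ of its triangles within $S$. By Lemma~\ref{L:dual}(iii), we may assume that $S$ meets each part in $sn+o(n)$ vertices for a constant $s$. A good edge with an end of value $1$ shows that $s\geq1/2$.

Suppose that $s<1$. For almost all $w\notin S$, the edges within $S$ that form triangles with $w$ have $\pi$-weight $o(n)$, so $w$ has at least $sn-o(n)$ $F$-neighbours in $S$. Thus $s=1/2$, and $F$ has $\frac34n^2-o(n^2)$ edges between $S$ and its complement. This is impossible, as each of the at most $n^2/4$ entries supplies at most two such edges. Hence $s=1$. It follows that $\sum_{v\notin S}p_v^3=o(n)$, and so $g(H)\leq|E(H)|+o(n^2)$.

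Define $\bar g=\min\{g,3\}$ on $H$ and $\bar g=3$ on the other edges of $K$. Then
\begin{equation}\label{E:mean}
\bar g(K)\leq9n^2-2|E(H)|+o(n^2)\leq\tfrac92n^2+o(n^2),
\end{equation}
so $\bar g$ has mean at most $3/2+o(1)$. For each vertex $v$ define the vectors $I_v=(\bar g(uv))_u$ and $O_v=(\bar g(vw))_w$, and let $\|\cdot\|$ denote the mean absolute value of the coordinates. By Lemma~\ref{L:dual}(i), for each edge $uv$ of $K$ within $S$, almost all coordinates of $I_u+O_v$ are at least $3-\bar g(uv)-o(1)$.

Call a random edge $uv$ of $K$ \emph{tight} if $\mathbb E\,\bar g(uv)=o(1)$ and each of $u,v$ is within $o(1)$ of uniform on $V$ in total variation. For a tight edge, the preceding lower bound and \eqref{E:mean} give
\begin{equation}\label{E:tight}
\mathbb E\,\|I_u+O_v-3\|=o(1).
\end{equation}
An edge $uv$ within $S$ chosen with probability proportional to $\pi$ is tight. Its existence forces equality throughout \eqref{E:mean} up to $o(n^2)$, so almost every vertex is in $n/4-o(n)$ entries.

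Given this $uv$, choose $w$ uniformly subject to $wu\in F$, ignoring the event of probability $o(1)$ that there are fewer than $n/5$ choices. Then $wu$ is asymptotically uniform in $F$. Since $\bar g(wu)=3$, \eqref{E:tight} shows that $vw$ is tight as well. Applying \eqref{E:tight} to $vw$, we see that two independent choices $w,w'$ satisfy $\mathbb E\|O_w-O_{w'}\|=o(1)$. So for almost every $w$ there are $n/4-o(n)$ vertices $w'$ in its part with $\|O_w-O_{w'}\|=o(1)$. After passing to a subsequence, almost all of each part is therefore divided into at most four \emph{types} of linear size, such that the vectors $O_w$ are at distance $o(1)$ within a type and $\Omega(1)$ between types.

Now \eqref{E:tight} for $uv$ also says that, for almost every $x$, the coordinates $O_x(u)$ and $I_x(v)$ sum to $3$ up to an expected error $o(1)$, when $uv$ is chosen between the other two parts. Hence $\|I_x-I_{x'}\|=\|O_x-O_{x'}\|+o(1)$ outside a set of $o(n)$ vertices, and the vectors $I_x$ define the same types. In particular, $\bar g$ is constant between any two types, up to a total error $o(n^2)$.

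By \eqref{E:tight}, the type of either end of a tight edge determines the type of the other. More precisely, there is a permutation $\sigma$ of the types, with $|\sigma C|=|C|+o(n)$, such that any tight edge goes from a type $C$ to $\sigma C$ with probability $1-o(1)$. Applying this to $uv$ and $vw$, we see that almost all edges of $F$ go from $\sigma^2C$ to $C$ for some $C$. For every $C$, the constant value of $\bar g$ is thus $3-o(1)$ from $\sigma^2C$ to $C$. It is $o(1)$ from $\sigma C$ to $\sigma^2C$, because the distribution of $vw$ has bounded density. So $\sigma^3$ has no fixed point. On the other hand, each type meets $\Omega(n^2)$ edge-disjoint triangles of $F$, so $\sigma^6$ is the identity.

Since $\sigma$ moves each type to the next part, all its orbits have length $6$. Place the types of each orbit alternately on two sides. Then each part is almost bisected and almost all entries are inner. This is a split, contrary to $r=0$.
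\end{proof}

It remains to turn fractional decompositions into exact ones. An \emph{allowed decomposition} is a decomposition into allowed triangles. An \emph{absorber} for a graph $C$ is a graph $A$, edge-disjoint from $C$, such that $A$ and $A\cup C$ both have allowed decompositions.

\begin{lemma}\label{L:absorber}
Let $C$ be a divisible subgraph of a trimmed graph $H$, with $O(1)$ edges and $\varphi(C)=0$. Then $H$ contains an absorber for $C$ whose size is bounded in terms of the size of $C$.
\end{lemma}

\begin{proof}
Let $B=V(C)$. Colour each vertex outside $B$ by its part, its class (if $r>0$) and its neighbourhood in $B$. Apply Theorem~\ref{T:reg} to $H-B$ with a sufficiently large constant $h$. Restore $B$ and its edges to the surviving vertices, but no edges within $B$. This gives a trimmed graph $H'$.

For each edge of $C$, subtract from $C$ an allowed triangle on that edge whose other edges are in $H'$. Apply Lemma~\ref{L:fill} in $H'$ to the result. We obtain an expression for $C$ as a sum of boundedly many positive and negative allowed triangles. Each edge of $C$ occurs once, positively, and no other edge within $B$ occurs.

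Consider a vertex $v\notin B$ of this expression. The edges opposite $v$ in its triangles form a bipartite multigraph in which each vertex meets equally many positive and negative edges. Direct the positive edges one way and the negative edges the other, and decompose the result into directed cycles. Replace $v$ by a separate copy for each cycle. The sum is still $C$, and each edge at a copy of $v$ is now in exactly one positive and one negative triangle. Later operations of this kind preserve that property.

After all vertices outside $B$ have been treated, the negative triangles are edge-disjoint, with union $A$ say, and the positive triangles decompose $A\cup C$. By Theorem~\ref{T:reg} and the choice of colours, this configuration embeds in $H$ with $B$ fixed and all its triangles allowed.
\end{proof}

We now build one graph that absorbs every possible remainder in a given sparse graph. Such graphs were introduced by Delcourt and Postle \cite{DPref} under the name omni-absorbers. The use of a sparse generating family is in the spirit of Keevash \cite{Kee}, and the use of a network of bounded degree is in the spirit of Montgomery \cite{Mon}.

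\begin{lemma}\label{L:omni}
Let $R$ be a subgraph of a trimmed graph $H$ with maximum degree at most $\Delta$, where $1\leq\Delta=o(n/\log^2n)$. Then $H-R$ has a subgraph $A$ of maximum degree $o(n)$ that is an absorber for every divisible $L\subseteq R$ with $\varphi(L)=0$.
\end{lemma}

\begin{proof}
A \emph{flow} is a sum of closed walks in the complete graph on $V(H)$, where opposite steps cancel. A flow supported on a forest is zero. We first find a multiset $\C$ of closed walks of length at most $4$ such that, for every divisible $L\subseteq R$, some submultiset has sum $-L$. Steps from a vertex to itself are omitted throughout.

Choose $U\subseteq V(H)$ whose size is a power of $2$ and is $\Theta(\sqrt{\Delta n})$. Choose a map $v\mapsto\hat v$ from $V(H)$ to $U$ that fixes $U$ and has fibres of size $O(n/|U|)$. For each edge $uv$ of $R$, put the walk $v,u,\hat u,\hat v,v$ in $\C$. Subtracting from $-L$ the walks for the edges of $L$ leaves its image on $U$, since the pairs $\{v,\hat v\}$ form a forest. The values of this image are bounded by the multiplicities of a fixed multigraph on $U$ of maximum degree $O(\sqrt{\Delta n})$.

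We continue recursively. Suppose that we must generate the flows on a set $U'$ that are bounded by a multigraph $\mu$ of maximum degree $\Delta'$. Divide $U'$ into equal halves $U^0,U^1$ and fix a perfect matching between them. Write $u^i$ for the end in $U^i$ of the matching edge at $u$. For each edge $\{u,v\}$ of $\mu$, in both orders, and each $i\in\{0,1\}$, put the walk $u,v,v^i,u^i,u$ in $\C$. Let $\bar\mu$ be obtained from $\mu$ by contracting the matching and deleting loops.

Regard a flow bounded by $\mu$ as a multiset of arcs. Its contraction is an Eulerian multidigraph. Halving the multiplicities and using the integrality theorem for circulations, we can divide its arcs into two Eulerian multidigraphs, each bounded by $\lceil\bar\mu/2\rceil$. Subtracting the appropriate walks moves one of these to $U^0$ and the other to $U^1$, and nothing remains on the matching. The multigraph $\lceil\bar\mu/2\rceil$ has maximum degree at most $\Delta'+|U'|/2$. We recurse in both halves until they are single vertices. There are $O(\log n)$ levels and the degrees remain $O(\sqrt{\Delta n})$. So each vertex is on $O(\sqrt{\Delta n}\log n)=o(n)$ walks of $\C$.

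The \emph{signature} of a chain $c$ is $(\partial c,\varphi(c))$. For distinct $u,v\in V(H)$, let $s(u,v)=-s(v,u)$ be the signature of a fixed shortest path in $H$ from $u$ to $v$. The \emph{basic} signatures are the $s(u,v)$, with roots $u$ and $v$, and the vectors $(0,\pm\ell)$ for $\ell$ in the basis of $\Lambda$, with no roots.

Any trimmed graph containing the roots has a set of $O(1)$ edges with a given basic signature. Indeed, take a path of length $2$ between the roots, if there are any, and add circulations to correct its $\varphi$-value. Then replace each backward edge by the two other edges of an allowed triangle with a new vertex. Replace each forward edge first by two backward edges in the same way, and then by four forward edges. All the resulting edges are distinct and forward.

We now specify \emph{items}, each having a basic signature, and \emph{groups}, each consisting of $O(1)$ items whose signatures sum to zero.
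\begin{itemize}
\item Each edge $uv$ of $R$ is an item with signature $s(u,v)$.
\item Each walk in $\C$ has an item with signature $s(u,v)$ for each of its steps from $u$ to $v$, and $O(1)$ rootless items that make the sum zero. These items form a group.
\item For each pair $\pm\tau$ of basic signatures occurring above, take a digraph from Theorem~\ref{T:super} whose sources and sinks are the above items with signatures $\tau$ and $-\tau$ respectively, discarding surplus sources or sinks. Each of its other vertices has two new items, with signatures $\tau$ and $-\tau$, which form a group. Each arc also gives a group, consisting of the $\tau$-item at its tail and the $(-\tau)$-item at its head.
\end{itemize}
There are $o(n^2)$ items, each vertex is a root of $o(n)$ of them, and each item is in $O(1)$ groups. By the greedy principle we can realise the items outside $R$ as disjoint sets of $O(1)$ edges in $H-R$. By the same principle and Lemma~\ref{L:absorber}, we can then give each group its own absorber, using new edges. Let $A$ be the union of these items and absorbers. It has maximum degree $o(n)$.

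Given $L$, select walks of $\C$ with sum $-L$, and take the group of each unselected walk. Consider the edges of $L$ together with the items of the selected walks. Among these, $s(u,v)$ and $s(v,u)$ occur equally often. All their signatures sum to zero because $\varphi(L)=0$, so by linear independence $(0,\ell)$ and $(0,-\ell)$ also occur equally often for each basis vector $\ell$. In each digraph, join the corresponding sources and sinks by disjoint paths. Take the groups of the arcs on these paths and of the internal vertices off them.

The groups taken partition the items outside $R$ together with the edges of $L$. Decompose each of these groups together with its absorber, and each other absorber by itself. This gives an allowed decomposition of $A\cup L$, and the case $L=\emptyset$ gives one of $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The second assertion is Lemma~\ref{L:examples}(a). For the first, it suffices to decompose the graph $H$ given by Lemma~\ref{L:clean}, since this contradicts the choice of $P$.

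Let $c=1/2000$ and $q=n^{-c/5}$. Select each edge of $H$ independently with probability $q$. By Chernoff's inequality we obtain a graph $R_0$ of maximum degree $O(qn)$ such that each edge of $H$ is in at least $q^2n/3$ allowed triangles whose other two edges are in $R_0$. By the greedy principle, extend $R_0$ to an edge-disjoint union $R$ of allowed triangles with maximum degree $O(\sqrt q\,n)$. Take $A$ from Lemma~\ref{L:omni}. Then $H'=H-R-A$ is a divisible trimmed graph with $\varphi(H')=0$.

Apply Lemma~\ref{L:robust} to $H'$ a total of $n$ times, each time omitting the triangles whose accumulated weight exceeds $\sqrt n-1$. Only $O(\sqrt n)$ triangles on each edge are omitted. The average is a fractional decomposition $x$ into allowed triangles with all weights at most $n^{-1/2}$.

Select each triangle $T$ independently with probability $\sqrt n\,x(T)$. With positive probability each edge of $H'$ is in $(1\pm n^{-1/5})\sqrt n$ selected triangles. Apply Theorem~\ref{T:nibble} to the hypergraph on $E(H')$ formed by these triangles, using for each vertex of $H'$ the set of selected triangles containing it. We obtain edge-disjoint allowed triangles that cover all of $H'$ except a graph of maximum degree at most $n^{1-c}$.

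Cover the remaining edges of $H'$ one at a time by allowed triangles with two unused edges in $R_0$, choosing no vertex as the third vertex more than $n^{1-c/2}$ times. At each step only $O(n^{1-c/2})=o(q^2n)$ candidates are excluded, so this succeeds. Let $L$ be the unused part of $R$. Since $H-L$ has an allowed decomposition, $L$ is divisible and $\varphi(L)=0$. So $A\cup L$ has a triangle decomposition, and with the triangles already chosen it gives a decomposition of $H$.
\end{proof}

\section{Conclusion}

Our proof gives no useful value of $n_0$, and the conjecture of Daykin and H\"aggkvist remains open for small orders. It would also be interesting to determine all large divisible tripartite graphs with every $d(v)\geq3n/4$ and no triangle decomposition. Theorem~\ref{T:counter} gives some, and by Theorem~\ref{T:frac} all of them have fractional decompositions. Finally, one could look for an analogue of Lemma~\ref{L:dual} for larger cliques, with a view to completing sparse partial block designs and sets of mutually orthogonal partial latin squares.

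\end{document}
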